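\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{An upper bound within a factor $n^{O(\log\log n)}$ of the Erd\H{o}s-Szekeres conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Erd\H{o}s and Szekeres conjectured that the number $ES(n)$ of points in general position needed to force a convex $n$-gon in the plane equals $2^{n-2}+1$. The best upper bound in the literature exceeds this value by a factor $2^{O(n^{1/3})}$. We reduce the factor to an almost polynomial one:
$$ES(n)\le 2^n\, n^{O(\log\log n)}.$$
\end{abstract}

\section{Introduction}

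Write $ES(n)$ for the least $N$ such that among any $N$ points of the plane, no three collinear, some $n$ are in convex position. Erd\H{o}s and Szekeres \cite{ES35,ES61} showed that $2^{n-2}+1\le ES(n)\le\binom{2n-4}{n-2}+1$ and conjectured that the first inequality is an equality.

The upper bound was lowered in 1998 by Chung and Graham \cite{CG}, Kleitman and Pachter \cite{KP}, and T\'oth and Valtr \cite{TV}. In 2015, Mojarrad and Vlachos \cite{MV} and Norin and Yuditsky \cite{NY} brought it down to about $\frac7{16}\binom{2n-4}{n-2}$. Suk \cite{S} then found the correct base of the exponent by proving $ES(n)\le 2^{n+O(n^{2/3}\log n)}$. The error term was improved to $O(\sqrt{n\log n})$ by Holmsen, Mojarrad, Pach and Tardos \cite{HMPT}, and very recently to $O(n^{1/3})$ by Hu, Shao and Shen \cite{HSS}. We show that it is at most barely more than logarithmic.

\begin{theorem}\label{main}
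There is an absolute constant $C$ such that, for all $n\ge3$,
$$ES(n)\le 2^{\,n+C\log n\log\log n}.$$
\end{theorem}

All logarithms are binary. The exact conjecture remains open.

We encode points by lattice paths that record the lengths of convex chains, an idea found in \cite{MS,NY,BB}. The closest earlier work is \cite{HSS}. There, a family of nearby paths is used to reduce the excess of the path length over $n$ by a constant factor, and this step is repeated. We also reduce the excess geometrically. In \cite{HSS}, however, each step retains just one family of nearby paths, and the losses accumulate. We retain almost all points, divided into classes, and bound the number of classes whose paths are near any given path. The main new step merges classes, so that this number does not accumulate. Like Suk \cite{S}, we obtain polygons by joining chains from well separated regions.

Section 2 introduces \emph{rankings}, our version of the encoding. Section 3 shows that a bound on the number of nearby classes can be extended to a larger radius. It uses two results from analysis and probability, Theorems \ref{kmt} and \ref{dc}. In Section 4 we construct groups of points that have nearby paths but are well separated in the plane, and in Section 5 we study the polygons they span. The last section contains the proof of Theorem \ref{main}.

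\section{Preliminary results}

Throughout, $n$ is large, and $P$ is a finite set in general position, with distinct $x$-coordinates and no convex $n$-gon. All point sets below are subsets of $P$. We write $p\to_\theta q$ if $q-p$ is a positive multiple of $(\cos\theta,\sin\theta)$.

\begin{definition}[Chains]
A \emph{chain} of length $k\ge0$ is a sequence $p_0\to_{\theta_1}\cdots\to_{\theta_k}p_k$ with $0<\theta_{i+1}-\theta_i<\pi$.
\end{definition}

A closed polygonal line with edge directions $\theta_1<\dots<\theta_k<\theta_1+2\pi$ is convex. So if its vertices lie in $P$, then $k<n$.

\begin{definition}[Dials and profiles]
A \emph{dial} of period $T$ is a nondecreasing function $f:\R\to\Z$ with $f(\theta+2\pi)=f(\theta)+T$ whose \emph{clock} $c(\theta)=f(\theta)+f(\theta+\pi)$ takes every integer value. Its \emph{profile} is the function $U:\Z\to\Z$ given by $U(c(\theta))=f(\theta)$.
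\end{definition}

The profile is well defined, because both summands of $c$ are monotone. It satisfies
$$U(i+1)-U(i)\in\{0,1\},\qquad U(i)+U(i+T)=i.$$
Hence it is determined by its $T$ increments on $[0,T]$. Adding a multiple of $T$ to $f$ does not change $U$.

Any nondecreasing $h:\R\to\Z$ with $h(\theta+2\pi)=h(\theta)+T$ can be replaced by a dial that agrees with it on $\Theta+\pi\Z$, for a given finite set $\Theta$. Indeed, split the jumps of $h$ into unit jumps, placed outside this set and distinct modulo $\pi$.

\begin{definition}[Local labelings and rankings]
Suppose each $p\in X$ has a dial $f_p$ of period $T$, with clock $c_p$ and profile $U_p$. The \emph{distance} between $p$ and $q$ is $\max_i|U_p(i)-U_q(i)|$, and diameters always refer to this distance. A labeling of $X$ is \emph{$(R,K)$-local} if every subset of diameter at most $R$ carries at most $K$ labels. The dials and the labeling form a \emph{ranking} of period $T$ if
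\begin{equation}\label{valid}
f_p(\theta)<f_q(\theta)\quad\text{whenever $p\to_\theta q$ and $p,q$ have the same label.}
\end{equation}
\end{definition}

\begin{lemma}\label{count}
In a ranking, let $p\to_\theta q$ have the same label. Then $U_p(z)\ne U_q(z)$ for every integer $z$ between $c_p(\theta)$ and $c_q(\theta)$, inclusive. In particular, a set with an $(R,K)$-local ranking of period $T$, where $R\ge0$, has at most $K2^T$ points.
\end{lemma}
\begin{proof}
Replacing $(p,q,\theta)$ by $(q,p,\theta+\pi)$ if necessary, assume $i=c_p(\theta)\le j=c_q(\theta)$. Since $q\to_{\theta+\pi}p$, for $i\le z\le j$ we have
$$U_q(z+T)\le U_q(j+T)<U_p(i+T)\le U_p(z+T).$$
So $U_p(z)\ne U_q(z)$, and each profile belongs to at most $K$ points.
\end{proof}

The classical bound is recovered as follows.

\begin{corollary}\label{start}
For every $T\ge2n$, the set $P$ has a ranking of period $T$ with a single label. Hence $|P|\le4^n$.
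\end{corollary}
\begin{proof}
For $-\pi/2\le\theta<\pi/2$, let $h_p(\theta)$ be the largest length of a chain ending at $p$ with all directions in $(-\pi/2,\theta]$. For $\pi/2\le\theta<3\pi/2$, use directions in $(\pi/2,\theta]$ and add $n$. These chains are cups and caps, so their lengths are less than $n$. Extend by $h_p(\theta+2\pi)=h_p(\theta)+T$. Appending an edge to a chain gives \eqref{valid}. Finally, pass to dials, keeping the values at all directions spanned by $P$.
\end{proof}

The next lemmas modify a ranking while keeping it local. In them, all periods are at most $3n$, and $\eta$ is an integer with $2\le\eta\le n$.

\begin{lemma}[Changing the dials]\label{track}
Let $X$ have dials $f_p$ of period $T$ and an $(R,K)$-local labeling. Let $h_p:\R\to\Z$ be nondecreasing functions with $h_p(\theta+2\pi)=h_p(\theta)+T'$ that satisfy \eqref{valid} for this labeling. Suppose that, for each $p$, a full turn splits into $s$ intervals on each of which $h_p-f_p$ varies by at most $4\eta$. Then a subset of at least $|X|/n^{O(s)}$ points has an $(R-24\eta,K)$-local ranking of period $T'$.
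\end{lemma}
\begin{proof}
Choose directions $\theta_p(i)$ with $c_p(\theta_p(i))=i$ and $\theta_p(i+T)=\theta_p(i)+\pi$. Replace $h_p$ by a dial that agrees with it at these directions and at those spanned by $P$. This gives a ranking, with profiles $U'_p$.

In comparing profiles we may assume $0\le h_p(\theta_p(0))<T'$. Then there is an integer step function $e$ on $[0,2T)$, with at most $s+1$ steps and values $O(n)$, such that
$$|h_p(\theta_p(i))-U_p(i)-e(i)|\le4\eta.$$
This holds for all $i$ if we put $e(i+2T)=e(i)+T'-T$. Keep the points with the most frequent $e$. The new clock at $\theta_p(i)$ is within $8\eta$ of $i'=i+e(i)+e(i+T)$, so $|U'_p(i')-U_p(i)-e(i)|\le12\eta$. As $i'$ does not depend on $p$, old distances exceed new ones by at most $24\eta$.
\end{proof}

\begin{definition}[Falls]
Let $J_p$ be an open arc of directions, and let $g_p:J_p\to\{0,\dots,n\}$ be nondecreasing in the counterclockwise order. Lift $J_p$ to a real interval. A \emph{fall} is a pair $\theta<\varphi$ in $J_p$ with $(g_p-f_p)(\varphi)\le(g_p-f_p)(\theta)-2\eta$. Falls are \emph{successive} if each ends no later than the next begins.
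\end{definition}

The step function $g_p-f_p$ decreases only at jumps of $f_p$, and only by one unit at a time.

\begin{lemma}\label{few}
Suppose that $g_p$ does not have $k$ successive falls.
\begin{itemize}
\item[1.] From any direction to a later one, $g_p-f_p$ decreases by less than $2k\eta$.
\item[2.] If it also never increases by more than $B$, then $J_p$ splits into $O(k+B/\eta)$ intervals on each of which it varies by at most $4\eta$.
\end{itemize}
\end{lemma}
\begin{proof}
A decrease by $2k\eta$ contains $k$ successive falls. For the second part, start a new interval whenever the value has moved by at least $2\eta$ since the start of the current one. Fewer than $k$ moves are downward, each by exactly $2\eta$. So at most $k+B/(2\eta)$ are upward.
\end{proof}

\begin{lemma}[Shortening]\label{short}
Let $X$ have an $(R,K)$-local ranking of period $T$. Suppose that every $g_p$ has $k$ successive falls, and that $g_p(\theta)<g_q(\theta)$ whenever $p\to_\theta q$ have the same label and $\theta$ lies on both arcs $J_p,J_q$. Then a subset of at least $|X|/n^{O(k)}$ points has an $(R-24\eta,K)$-local ranking of period $T-k\eta$.
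\end{lemma}
\begin{proof}
Lift $J_p$ so that $0\le f_p\le2T$ on it. Let $b_i$ be the value of $g_p-f_p$ at the start of the $i$th fall. Within this fall, take the first visit to $b_i-2\eta$ and the last visit to $b_i$ before it. The directions strictly between these visits form the $i$th \emph{window}. As $f_p$ jumps at both ends, the window has the form $\{u_i\le f_p\le v_i\}$. On it, $g_p-b_i+1$ stays within $2\eta$ of $f_p$ and grows from $u_i$ to $v_i-2\eta+2\le v_i-\eta$. The windows are disjoint, and $v_k<u_1+T$.

Keep the points with the most frequent list $(u_i,v_i,b_i)_{i\le k}$. On the turn where $u_1\le f_p<u_1+T$, put $h_p=g_p-b_i+1-(i-1)\eta$ on the $i$th window, and $h_p=f_p-i\eta$ on the gap following it. Extend by $h_p(\theta+2\pi)=h_p(\theta)+T-k\eta$.

The windows and gaps receive disjoint, increasing ranges of values, and these ranges do not depend on $p$. Let $p\to_\theta q$ have the same label, so that $f_p(\theta)<f_q(\theta)$. If these two values lie in the same window, then $h_p(\theta)<h_q(\theta)$ by the assumption on $g$. Otherwise the same inequality is immediate. Now apply Lemma \ref{track}.
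\end{proof}

Here is the plan. We maintain a ranking of period $n+O(r)$ with $K$ much smaller than $2^r$, and we halve $r$ repeatedly. If the period is too long, then many points must have many falls, since otherwise two long chains would form a convex $n$-gon. Lemma \ref{short} shortens the period, but its use requires new labels, so $K$ grows. To reset $K$, we find points enclosed by three long chains. These chains limit the chains between them, whatever the old labels are, so the old labels can be forgotten.

We now fix the parameters. Let $\eps$ be a small absolute constant, a power of $1/2$, chosen in the last section. Let $r$ be a power of two with
\begin{equation}\label{range}
10\eps^{-1}\log n\log\log n\le r\le n/1200,
\end{equation}
and put
$$\Lambda=2^{\eps r},\qquad\kappa=2^{-5000/\eps},\qquad\eta=\kappa^{5000}r.$$
Constants in $O(\cdot)$ are absolute. We take $n$ large in terms of $\eps$. Since $\Lambda\ge n^{10\log\log n}$, every factor $n^{C(\eps)}$ that occurs is at most $\Lambda$. This applies in particular to $n^{O(r/\eta)}$.

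\begin{definition}[Admissibility]
A radius $R$ is \emph{admissible} if $\kappa^{4900}r\le R\le\kappa r$. An $(R,K)$-local ranking of period $T$ is \emph{admissible} if $R$ is admissible, $K\le2^{r/2}$ and $n<T\le n+2400r$.
\end{definition}

\section{Enlarging the radius}

In this section we show that, on a suitable large subset, local labelings remain local at a much larger radius. We do this by moving the profiles to a Gaussian space.

The first tool is the dyadic coupling of Koml\'os, Major and Tusn\'ady \cite[Lemma 1]{KMT}; see also \cite[Section 6]{LT}. For a sequence $x$ and an interval $J$, write $x(J)=\sum_{i\in J}x_i$.

\begin{theorem}[\cite{KMT}]\label{kmt}
Let $N$ be a power of two. Independent uniform signs $\xi_1,\dots,\xi_N$ and independent standard normal variables $\zeta_1,\dots,\zeta_N$ can be coupled so that the following holds with $Q(J)=(\xi(J)^2+\zeta(J)^2)/|J|$. We have $|(\xi-\zeta)([N])|=O(1+Q([N]))$, and for every dyadic interval with halves $J',J''$,
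$$|(\xi-\zeta)(J')-(\xi-\zeta)(J'')|=O(1+Q(J')+Q(J'')).$$
\end{theorem}

In \cite{KMT} these bounds are given, without the $\zeta$-terms, when the sums of signs involved are at most a small constant times the length of the interval. Outside that range they are trivial, since then the length is $O(Q)$, and $|\zeta(J)|\le|J|+Q(J)$.

\begin{lemma}\label{couple}
Let $T\le3n$. There are a set $E\subset\R^T$ with $|E|\le\Lambda$ and a coupling of the simple random walk $S$ and the Gaussian random walk $B$, both with $T$ steps, such that with probability at least $1-2^{-3000r}$ we have $\|B-S-e\|_\infty\le\eta$ for some $e\in E$.
\end{lemma}
\begin{proof}
Use Theorem \ref{kmt} with $T\le N<2T$, and expand $\zeta-\xi$ in the Haar basis. This writes $B-S$ as a linear function plus one tent function for each dyadic interval. Call the absolute height of a tent the \emph{weight} of its interval, adding the height of the linear function to the weight of $[N]$. Theorem \ref{kmt} bounds the weights. A \emph{branch} consists of all dyadic intervals containing a given index.

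The union of $k$ given branches has weight $O(k\log N+q(\xi)+q(\zeta))$, where $q(x)=\sum x(J)^2/|J|$ is summed over its intervals and their halves. The form $q$ has trace $O(k\log N)$. It involves at most $2k$ intervals of each length. So, by the row sums of its Gram matrix, its norm satisfies
$$\|q\|\le\sum_{j\ge0}2^{-j/2}\bigl(1+\min(2k,2^j)\bigr)=O(\sqrt k).$$
For $x=\zeta$, diagonalization gives $\mathbb E\exp(q(x)/4\|q\|)\le\exp(\operatorname{tr}q/2\|q\|)$. The same holds for $x=\xi$: write the exponential as a Gaussian average of exponentials of linear forms, and use $\cosh u\le\exp(u^2/2)$. Thus $q(x)>2\operatorname{tr}q+4\|q\|y$ has probability at most $\exp(-y)$.

Take $y=3000r+k\log N+1$. With the required probability, every union of at most $k$ branches has weight $O(\sqrt k\,r+k^{3/2}\log n)$. This is less than $k\eta/2$ if $k$ is a large enough constant depending on $\eps$.

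In this event, keep choosing a branch that has weight more than $\eta/2$ outside the branches already chosen. We stop after fewer than $k$ choices. The terms not chosen contribute at most $\eta/2$ at each index. The chosen terms have total variation at most $k\eta$. So their sum is within $\eta/2$ of a function with $O(k)$ steps whose values are multiples of $\eta/4$ of size $O(k\eta)$. There are $n^{O(k)}\le\Lambda$ such functions.
\end{proof}

The second tool is displacement convexity in normed spaces \cite[p.~908]{Vi}, \cite{O}; see \cite[Section 5]{OS} for this formulation.

\begin{theorem}[\cite{Vi,O}]\label{dc}
Let $|\cdot|$ be a smooth, strongly convex norm on $\R^T$. Two absolutely continuous, compactly supported probability measures have a unique coupling $(x,y)$ minimizing $\mathbb E|x-y|^2$. If $\phi_s$ is the density of $(1-s)x+sy$, then $\int\phi_s\log\phi_s$ is convex in $s\in[0,1]$.
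\end{theorem}

Let $\gamma$ be the law of $B$. Put $\|x\|=\max_{0\le i\le T}|x_i/2-x_T/4|$, where $x_0=0$, and let $N_a$ denote the closed $a$-neighborhood in this norm. Note that $\|x\|\le\|x\|_\infty$.

\begin{corollary}\label{interp}
Let $\mu_0\le D_0\gamma$ and $\mu_1\le D_1\gamma$ be compactly supported probability measures that have a coupling with $\|x-y\|\le a$. Then, for $0\le s\le1$,
$$\gamma\bigl(N_{4sa}(\operatorname{supp}\mu_0)\bigr)\ge\frac1{2D_0^{1-s}D_1^s}.$$
\end{corollary}
\begin{proof}
Take a smooth, strongly convex norm with $\|x\|\le|x|\le2\|x\|$. In its optimal coupling, $|x-y|\le4a$ with probability at least $3/4$. Conditioned on this event, the coupling is optimal between its own marginals, which are at most $2D_0\gamma$ and $2D_1\gamma$. The density of $\gamma$ is log-concave, so Theorem \ref{dc} also holds for entropy relative to $\gamma$. Hence $(1-s)x+sy$ has relative entropy at most $\log(2D_0^{1-s}D_1^s)$. It lies in the stated neighborhood, and Jensen's inequality gives the claim.
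\end{proof}

The extremal choice in the next proof is in the spirit of Petridis' proof of Pl\"unnecke's inequality \cite{Pe}.

\begin{theorem}\label{enlarge}
Let $X$ have an admissible ranking, let $|X|\ge2^{n-1}$, and let $R$ be any admissible radius. There are $\rho\in[\kappa R,R]$ and $X'\subset X$ with $|X'|\ge|X|/\Lambda^2$ such that the following holds for every integer $L\ge\Lambda$. Every $(\rho,L)$-local labeling of a subset of $X'$ becomes $(100\rho,L^{8000})$-local after the deletion of at most $|X'|/L$ points.
\end{theorem}
\begin{proof}
Associate with $p$ the walk $S_p(i)=2U_p(i)-2U_p(0)-i$, $1\le i\le T$. Since $U_p(0)=-(T+S_p(T))/4$, the distance between $p$ and $q$ equals $\|S_p-S_q\|$. Each walk belongs to at most $K$ points. So for all but $2K2^{T-3000r}\le|X|/2$ points $p$, the event in Lemma \ref{couple} has probability at least $1/2$ given $S=S_p$. Hence there are $e\in E$ and $X_0\subset X$ with $|X_0|\ge|X|/(2\Lambda)$ such that, for $p\in X_0$ and $x_p=S_p+e$,
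$$\Pr\bigl(\|B-x_p\|\le\eta\mid S=S_p\bigr)\ge1/(2\Lambda).$$
Write $N_a(Y)$ for $N_a(\{x_p:p\in Y\})$. Call $Y$ \emph{$(a,D)$-diffuse} if there are probability measures $\nu_p$ on the balls $N_a(x_p)$, $p\in Y$, with $\sum\nu_p\le D\gamma$. By Hall's theorem, this holds if $|Y'|\le D\gamma(N_a(Y'))$ for all $Y'\subset Y$.

Put $a_j=2^{j-2}\kappa R\ge\eta$ and $D_j=2K2^T\Lambda^{1-j}$. The conditional laws of $B$ show that $X_0$ is $(a_0,D_0)$-diffuse. Given an $(a_j,D_j)$-diffuse set $X_j$, choose $X'\subset X_j$ maximizing
$$|X'|-D_{j+1}\gamma(N_{a_{j+1}}(X')).$$
By maximality, $X_{j+1}=X_j\setminus X'$ satisfies Hall's condition, so it is $(a_{j+1},D_{j+1})$-diffuse. Stop if $|X'|\ge|X_j|/2$, and otherwise continue with $X_{j+1}$. At step $j$ we have $2^{-j}|X_0|\le|X_j|\le D_j$, so $(\Lambda/2)^j\le2^{2500r}$. Thus we stop with $j\le5000/\eps$. Put $\rho=4a_j\in[\kappa R,R]$ and $D=D_j$. Then $|X'|\ge|X|/\Lambda^2$, the set $X'$ is $(\rho/4,D)$-diffuse, and
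$$\gamma(N_{\rho/2}(X'))\le\Lambda|X'|/D.$$

Now take a $(\rho,L)$-local labeling of a subset of $X'$. Choose a maximal collection of disjoint sets of diameter at most $100\rho$, each consisting of $L^{8000}$ points with distinct labels. It suffices to show that their union $W$ has at most $|X'|/L$ points.

For $p\in W$, let $\nu_p'$ be the average of the measures $\nu_q$ over the set containing $p$. Let $W_\ell$ be the part of $W$ with label $\ell$, and let $\mu_0$ and $\mu_1$ be the averages of $\nu_p$ and $\nu'_p$ over $W_\ell$. Each chosen set meets $W_\ell$ at most once, so
$$\mu_0\le\frac{D}{|W_\ell|}\gamma,\qquad\mu_1\le\frac{D}{L^{8000}|W_\ell|}\gamma.$$
These measures can be coupled within distance $101\rho$. Corollary \ref{interp} with $s=1/2000$ gives $\gamma(N_{\rho/2}(W_\ell))\ge L^4|W_\ell|/(2D)$. By locality, no vector lies in more than $L$ of these neighborhoods. Therefore $L^4|W|/(2D)\le L\Lambda|X'|/D$, and $|W|\le|X'|/L$.
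\end{proof}

\section{Separated groups}

\begin{definition}[Separated group]
A \emph{cell} of $p$ is a compact convex set $\Delta(p)$ containing $p$. The \emph{spokes} of $p$ are the at most $T$ lines through $p$ in whose directions $c_p$ is discontinuous. A set of $\Lambda$ points with cells is a \emph{separated group} if each of its points $p$ satisfies the following:
\begin{itemize}
\item[1.] No spoke of $p$ meets the cell of another member;
\item[2.] No line through $p$ meets the cells of two other members.
\end{itemize}
\end{definition}

The cells in a separated group are pairwise disjoint. We will use cells as labels, so they must be chosen locally. The following rounding lemma does this.

\begin{lemma}\label{box}
Let $Z$ be a set of at most $4^n$ objects with a pseudometric. Let $\rho>0$, $b\ge2$, $t\le3$, and let $y:Z\to\R^t$ be injective in each coordinate. Suppose that some pairs (object, box) are called good, including all pairs $(z,\{y(z)\})$. Then each $z$ can be given a closed axis-parallel box containing $y(z)$ so that:
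\begin{itemize}
\item[1.] The labeling by boxes is $(\rho,(bn)^{O(1)})$-local;
\item[2.] The objects whose boxes are not good split into families of size $b$ and diameter at most $2t\rho$. In each family, the boxes have pairwise disjoint projections to every axis.
\end{itemize}
\end{lemma}
\begin{proof}
In each coordinate, halve the ordered set of values recursively, so that at level $2n$ only single values remain. A level vector $l\in\{0,\dots,2n\}^t$ gives each object a current box, whose $i$th side is the convex hull of its part at level $l_i$. Start with all objects at $l=0$, and process the vectors in order of increasing sum. While the set $Z_l$ of objects at $l$ is nonempty, apply the first possible rule.
\begin{itemize}
\item[(a)] If a side of the current box of some $z$ is a point, give $z$ the box $\{y(z)\}$. Failing that, if the current box of some $z$ is good, give it to $z$. In both cases remove $z$.
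\item[(b)] Suppose that for some $z$ and $i$, the objects of $Z_l$ that are within $\rho$ of $z$ and share its first $i-1$ sides have fewer than $b$ different $i$th sides. Then move $z$ to the vector obtained by increasing $l_i$ by one.
\item[(c)] Remove a family as in part 2, with its current boxes.
\end{itemize}
Rule (c) is possible when (b) is not. Fix $z_0\in Z_l$. Given fewer than $b$ members, choose $z_1,\dots,z_t$ so that $z_i$ is within $\rho$ of $z_{i-1}$, shares its first $i-1$ sides, and has an unused $i$th side. Take $z_t$ as the next member.

For part 1, note that the last current box determines the assigned box. Take a set of diameter at most $\rho$. Classify its objects by their final level vector and, for each $i$, by the vector at which their $i$th level was last increased, if any. There are $n^{O(1)}$ classes. In one class, consider the objects with given first $i-1$ final sides. When the first of them made its last move in coordinate $i$, all the others were at the same vector and shared its first $i-1$ sides. So they have fewer than $2b$ final $i$th sides. Hence each class has at most $(2b)^t$ boxes.
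\end{proof}

\begin{theorem}\label{cells}
Let $X$ have an admissible ranking, with $|X|\ge2^{n-1}$. Let $\lambda$ be any $(R,L)$-local labeling of $X$, where $R$ is admissible and $L\ge\Lambda$. There are $\rho\in[\kappa R,R]$ and $Y\subset X$ with $|Y|\ge|X|/L^{O(1)}$ such that one of the following holds:
\begin{itemize}
\item[1.] Giving all points of $Y$ distinct labels is $(\rho,L^{O(1)})$-local;
\item[2.] The points of $Y$ have cells, the labeling by cells is $(100\rho,L^{O(1)})$-local, and $Y$ splits into separated groups of diameter at most $34\rho$, on each of which $\lambda$ is constant.
\end{itemize}
\end{theorem}
\begin{proof}
Take $\rho$ and $X'$ from Theorem \ref{enlarge}, and put $M=\Lambda^5$. Call a nonempty set of points with cells \emph{spread} if it has diameter at most $34\rho$, $\lambda$ is constant on it, and every line meets the cells of at most a $1/M$ fraction of its points.

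A spread set contains a separated group. Indeed, sample $\Lambda$ points independently. If a line through $p$ meets two cells not containing $p$, then a tangent from $p$ to one of them meets the other. So the probability of failure is at most $(\Lambda^2T+2\Lambda^3)/M<1$.

To get the second outcome, it is therefore enough to find $|X|/L^{O(1)}$ disjoint spread subsets of $X'$ whose labeling by cells is $(\rho,L^{O(1)})$-local. We then take one group from each, and apply Theorem \ref{enlarge} with a power of $L$ so large that at most half of the groups lose a point.

Put $m=3M$, let $j$ be least with $(3/4)^j\le1/M$, and put $b=4^j(6m+2)n=\Lambda^{O(1)}$.

\medskip\noindent\emph{Strips.}
Apply Lemma \ref{box} to the $x$-coordinates in each $\lambda$-class of $X'$, with only single points as good boxes. Each point gets an interval, which we view as a vertical \emph{strip}. If at least half of the points get good boxes, the first outcome holds. Otherwise, half of $X'$ splits into families of $b$ points, each with diameter at most $2\rho$, constant $\lambda$ and disjoint strips.

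Apply Theorem \ref{enlarge} to the labeling by $\lambda$ and the strip, deleting at most $|X'|/(4b)$ points, and discard the families that lose a point. At least $|X'|/(4b)$ families remain. On their union, this labeling is $(100\rho,H)$-local for an integer $H=L^{O(1)}$.

\medskip\noindent\emph{Triangles and bands.}
By the ham-sandwich theorem, two lines split a family into four equal parts, and every line misses one of the four open quadrants. Iterating as in \cite{W}, we get $4^j$ parts of size $(6m+2)n$ such that every line meets at most $3^j$ of their convex hulls. Each hull has fewer than $n$ vertices, so it contains a triangle with more than $6m$ points of the family in its interior. Choose one such triangle per part, and number the $3\cdot4^j$ side lines. After shrinking the triangles generically, no side line is vertical, and no two side lines, even of different families, meet on the boundary of a strip.

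Fix the number of a side line and an index $1\le i<b$. For each family, let $x_1$ be the left end of its first strip, $x_2$ the right end of its $i$th strip, and $x_3$ the right end of its last strip. Let $y\in\R^3$ list the heights of the side line at $x_1,x_2,x_3$. A box containing $y$ gives three vertical segments, and hence two trapezoids, over $[x_1,x_2]$ and $[x_2,x_3]$. Their union is the \emph{band}; it contains the side line over $[x_1,x_3]$. Call the box good unless the band contains at least $m$ of the first $i$ points of the family and at least $m$ of the others.

Measure the distance between families by their leftmost points. Apply Lemma \ref{box}, with radius $5\rho$ and size $H^2$, to each class of families with the same $(\lambda,x_1,x_2,x_3)$. Do this for every side number and every $i$. Consider the families that meet a given set of diameter at most $\rho$. Their union has diameter at most $5\rho$, so they fall into $L^{O(1)}$ classes and have $L^{O(1)}$ bands in total. Hence the cells constructed below form a $(\rho,L^{O(1)})$-local labeling.

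\medskip\noindent\textbf{Case a:} \emph{For at least half of the families, all boxes are good.}

Take such a family and one of its side lines. Fewer than $2m$ points of the family lie in all $b-1$ bands of this line, since otherwise some $i$ would leave $m$ of them on each side. So each triangle has an interior point $p$ of the family that avoids some band of each of its three sides.

For each side, take the trapezoid of that band whose $x$-range contains $p$, and the closed part of the vertical slab over this range that lies beyond the trapezoid and contains $p$. Let $\Delta(p)$ be the intersection of these three convex regions. It lies in the triangle, and there are $O(1)$ choices for it once the three bands are known. One such point from each triangle gives a spread set.

\medskip\noindent\textbf{Case b:} \emph{For some side number and some $i$, at least a $1/(6\cdot4^jb)$ fraction of the families have boxes that are not good.}

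These families split into collections of size $H^2$, whose points have diameter at most $34\rho$. In a collection, the vertical segments are disjoint at each of $x_1,x_2,x_3$. By the monotone subsequence theorem \cite{ES35}, some $H$ of the side lines have the same order at $x_1$ and $x_2$, or opposite orders there. In the second case they have the same order at $x_2$ and $x_3$, since two lines cross only once. Either way we get $H$ disjoint trapezoids, each containing $m$ points of its family. As the cell of such a point, take the intersection of the trapezoid with its strip.

These $mH$ points use at most $H$ strips. A non-vertical line meets the trapezoids over disjoint $x$-intervals, and between two cells of one trapezoid it crosses the boundary of a strip. So it meets at most $H+2H$ cells. A vertical line meets at most $H$. As $m=3M$, each collection gives a spread set.
\end{proof}

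\section{Properties of steady groups}

Let $\Delta,\Delta'$ be disjoint compact convex sets, and let $p\in P\cap\Delta$. Let $J_p$ be the open arc of directions for which $\Delta'$ lies strictly to the left of the directed line through $p$. For $\theta\in J_p$, let $g_p(\theta)$ be the largest length of a chain in $P\cap\Delta$ that ends at $p$, has $\Delta'$ strictly to the left of every edge, and whose last direction, if any, is not later than $\theta$ in $J_p$.

Such a chain runs counterclockwise around any $o\in\Delta'$, within an angle less than $\pi$. So it forms a convex polygon with $o$, and $g_p<n$. Appending an edge shows that
\begin{equation}\label{gvalid}
g_p(\theta)<g_{p'}(\theta)\quad\text{if $p,p'\in P\cap\Delta$, $p\to_\theta p'$ and $\theta\in J_p$.}
\end{equation}
These functions depend only on $\Delta$ and $\Delta'$, and not on any ranking. For members $p,q$ of a separated group, we write $J_{pq}$ and $g_{pq}$ for the arc and the function of $p$ given by $\Delta=\Delta(p)$, $\Delta'=\Delta(q)$.

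\begin{definition}[Steady group]
Let $a\in\{1,11\}$. A separated group is \emph{$a$-steady} if none of its functions $g_{pq}$ has $ar/\eta$ successive falls.
\end{definition}

\begin{lemma}\label{dich}
In Theorem \ref{cells}, let the ranking be $(R_0,K)$-local of period $T$, with $R_0$ admissible, and let $a\in\{1,11\}$. Then either the second outcome holds with all groups $a$-steady, or a subset of at least $|X|/L^{O(1)}$ points has a $(\kappa^2\min(R,R_0),KL^{O(1)})$-local ranking of period $T-ar$.
\end{lemma}
\begin{proof}
In the first outcome, give the points of $Y$ distinct labels, and let $g_p=0$ on the circle minus one direction. This function has $ar/\eta$ successive falls, so Lemma \ref{short} applies.

In the second outcome, if half of the groups are $a$-steady, keep these. Otherwise choose from each group that is not $a$-steady a point $p$ such that some $g_{pq}$ has $ar/\eta$ successive falls. Add $(\Delta(p),\Delta(q))$ to the label of $p$ in the ranking. Chosen points within distance $\rho$ have partners $q$ within distance $69\rho$, so the new labeling is $(\min(\rho,R_0),KL^{O(1)})$-local. By \eqref{gvalid}, Lemma \ref{short} applies again.
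\end{proof}

For $p\to_\theta q$, put
$$s(p,q)=f_q(\theta)-f_p(\theta),\qquad w(p,q)=s(p,q)+s(q,p).$$
If $i=c_p(\theta)$ and $j=c_q(\theta)$, then
\begin{equation}\label{shift}
s(p,q)=U_q(j)-U_p(i),\qquad j-i=s(p,q)-s(q,p).
\end{equation}

\begin{lemma}\label{poly}
The following statements hold in an $a$-steady group.
\begin{itemize}
\item[1.] $w(p,q)\ge T-n-4ar$.
\item[2.] If $q\to_\theta p$ and $J_{pq}$ is lifted into $(\theta,\theta+\pi)$, then for all $\varphi\in J_{pq}$,
$$-2ar\le g_{pq}(\varphi)-\bigl(f_p(\varphi)-f_p(\theta)\bigr)\le w(p,q)+4ar-(T-n).$$
\item[3.] If $p_1p_2p_3$ is a counterclockwise triangle, then
$$s(p_1,p_2)+s(p_2,p_3)+s(p_3,p_1)\ge T-n-6ar.$$
\end{itemize}
\end{lemma}
\begin{proof}
Let $I\ni\theta$ be the closed interval of directions from $\Delta(q)$ to $p$. Then $J_{pq}$ is the open interval between $I$ and $I+\pi$. No spoke of $p$ meets $\Delta(q)$, so $f_p$ is constant near $I$ and constant near $I+\pi$. Since $g_{pq}\ge0$, Lemma \ref{few} gives the lower bound in part 2.

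Now let $p_1,\dots,p_t$ be a pair or a counterclockwise triangle, indexed cyclically. Let $p_{v-1}\to_{\theta_v}p_v$, where $\theta_v<\theta_{v+1}$ and $\theta_{v+t}=\theta_v+2\pi$. Let $I_v\ni\theta_{v+1}$ be the interval of directions from $p_v$ to $\Delta(p_{v+1})$. For $t=2$, it begins where $J_{p_vp_{v-1}}$ ends. For $t=3$, it lies inside $J_{p_vp_{v-1}}$, because no line through $p_v$ meets two other cells. Choose $\varphi_v\in J_{p_vp_{v-1}}$ just before $I_v$, so that $f_{p_v}(\varphi_v)=f_{p_v}(\theta_{v+1})$.

Take a chain attaining $g_{p_vp_{v-1}}(\varphi_v)$, and put $p_{v-1}$ in front of it. The result is a chain from $p_{v-1}$ to $p_v$. Its directions increase, start in $I_{v-1}$ and end before $I_v$. So these $t$ chains form a closed line whose directions increase within one turn. Therefore
\begin{equation}\label{join}
\sum_vg_{p_vp_{v-1}}(\varphi_v)<n,\qquad\text{while}\qquad
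\sum_v\bigl(f_{p_v}(\varphi_v)-f_{p_v}(\theta_v)\bigr)=T-\sum_vs(p_v,p_{v+1}).
\end{equation}
Applying the lower bound of part 2 to every term gives parts 1 and 3. For $t=2$, applying it to one term only shows that the middle expression in part 2 is at most $w(p,q)+2ar-(T-n)$ near the end of $J_{pq}$. Lemma \ref{few} then gives the upper bound everywhere.
\end{proof}

\begin{definition}[Balanced point]
A point $p$ is \emph{balanced} if $|U_p(j)-U_p(i)-(j-i)/2|\le3\sqrt{r|j-i|}$ for all $i,j$.
\end{definition}

In the next lemma, the members of the group may have different labels. It is the source of the factor $\log\log n$ in Theorem \ref{main}.

\begin{lemma}\label{enclose}
Let $n<T\le3n$. An $11$-steady group of balanced points with diameter at most $r$ contains a point $p$ inside a triangle $q_1q_2q_3$ of other members, such that $w(p,q_v)\le338r$ for $v=1,2,3$.
\end{lemma}
\begin{proof}
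By \eqref{shift}, $w(p,q)=2\bigl(U_q(j)-U_p(i)-(j-i)/2\bigr)$, so
\begin{equation}\label{root}
w(p,q)\le6\sqrt{r\,|s(p,q)-s(q,p)|}+2r.
\end{equation}
Adding multiples of $T$ to the dials changes neither the profiles, nor $w$, nor the sums around triangles. So we may assume $0\le f_p(0)<T$, which gives $|s(p,q)|<2T$.

Suppose that $w\le W$ on a subset $G$ with $|G|\ge2n$, where $W\ge169r$. The convex hull of $G$ has fewer than $n$ vertices, so some triangle $o_1o_2o_3$ with vertices in $G$ has at least $|G|/(2n)$ points of $G$ inside. Keep those with the most frequent triple $(s(o_v,p))_{v\le3}$. They form a set $G'$ with $|G'|\ge|G|/n^5$.

Let $p,q\in G'$. Some vertex $o$ of the triangle lies to the left of the directed line $pq$. Since $s(o,p)=s(o,q)$, Lemma \ref{poly} gives
$$s(p,q)\ge-66r-s(q,o)-s(o,p)=-66r-w(q,o)\ge-66r-W.$$
The same holds for $s(q,p)$, and the sum of the two is at most $W$. Hence $|s(p,q)-s(q,p)|\le3W+132r\le4W$. By \eqref{root}, $w\le13\sqrt{rW}$ on $G'$.

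Start with the whole group and $W=169rn$. After $j$ rounds, $w\le169r\,n^{2^{-j}}$, which is at most $338r$ for $j=\lceil\log\log n\rceil$. As $\Lambda\ge n^{10\log\log n}$, more than $2n$ points remain. They are not in convex position, so one lies inside a triangle formed by three others.
\end{proof}

\section{Back to the main problem}

We prove two theorems. The first shortens the period at the cost of more labels. The second lengthens it a little, and its bound on the labels does not depend on the old one.

In both proofs it is enough to rank a $1/L^{O(1)}$ fraction of any subset with at least $2^n$ points, where $L=K\Lambda$ in the first and $L=\Lambda$ in the second. Indeed, we can repeat this on the remaining points, using new labels each time. Since $|P|\le4^n$, there are at most $nL^{O(1)}$ rounds, and this only multiplies the bound on the labels by $L^{O(1)}$.

\begin{theorem}\label{refine}
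Let $X$ have an admissible $(R,K)$-local ranking of period $T>n+10r$. After the deletion of at most $2^n$ points, it has a $(\kappa^2R,(K\Lambda)^{O(1)})$-local ranking of period $T-r$.
\end{theorem}
\begin{proof}
Assume $|X|\ge2^n$. Call an interval $[i,i+4r]$ \emph{lopsided} for $p$ if $|U_p(i+4r)-U_p(i)-2r|\ge r$. This depends only on $i$ modulo $T$. By Hoeffding's inequality, at most
$$K2^T\bigl(2Te^{-r/2}\bigr)^{5000}\le2^{n-1}$$
points have $5000$ lopsided intervals that are disjoint modulo $T$. Set these points aside. For each other point, take a maximal disjoint family of lopsided intervals modulo $T$, and call their endpoints its \emph{checkpoints}. There are fewer than $10^4$ checkpoints modulo $T$, and every lopsided interval contains one.

Apply Lemma \ref{dich} with $a=1$, $L=K\Lambda$, and the labeling of the ranking as $\lambda$. We only need to exclude a $1$-steady group with a single label and diameter at most $r$.

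Such a group has $\Lambda$ points, so two of them, $p$ and $q$, have the same checkpoints and equal profiles at these checkpoints. We may assume $p\to_\theta q$ and $i=c_p(\theta)\le j=c_q(\theta)$. By Lemma \ref{count}, $[i,j]$ contains no checkpoint. Since $U_q(j+T)<U_p(i+T)$, we have $U_p(j+T)-U_p(i+T)<r$. So $j-i<4r$, as otherwise $[i,i+4r]$ would be lopsided for $p$. Also $s(q,p)=U_p(i+T)-U_q(j+T)\le r$. By \eqref{shift},
$$w(p,q)=j-i+2s(q,p)<6r.$$
But Lemma \ref{poly} gives $w(p,q)\ge T-n-4r>6r$, a contradiction.
\end{proof}

\begin{theorem}\label{merge}
There is an absolute constant $C_0$ such that the following holds if $\eps$ is small enough. Let $X$ have an admissible ranking of period $T=n+10r$. After the deletion of at most $2^n$ points, it has a $(\kappa^3r,\Lambda^{C_0})$-local ranking of period $n+1200r$.
\end{theorem}
\begin{proof}
Assume $|X|\ge2^n$. The function $U_p(i)-i/2$ has period $2T$, so it suffices to check balance for $0\le i<2T$ and $0<j-i\le T$. By Hoeffding's inequality, at most $K2^T\cdot4T^2e^{-18r}\le2^{n-1}$ points are not balanced. Set them aside.

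Apply Lemma \ref{dich} with $a=11$, $R=\kappa r$, $L=\Lambda$ and constant $\lambda$. If it gave a ranking of period $T-11r=n-r$, then Lemma \ref{count} would imply $2^{n-1}\le K\Lambda^{O(1)}2^{n-r}$. This is false for small $\eps$, because $K\le2^{r/2}$. So we get $|X|/\Lambda^{O(1)}$ disjoint $11$-steady groups, with $\kappa^2r\le\rho\le\kappa r$.

From each group take $p,q_1,q_2,q_3$ as in Lemma \ref{enclose}, with $q_1q_2q_3$ counterclockwise. Let $u_v$ be the increase of $f_p$ from the direction of $p-q_v$ to that of $p-q_{v+1}$, so $u_1+u_2+u_3=T$. Keep only $p$, forget its old label, and label it by
$$\bigl(\Delta(p),\Delta(q_1),\Delta(q_2),\Delta(q_3),u_1,u_2,u_3\bigr).$$
This labeling is $(\rho,\Lambda^{O(1)})$-local. We now construct functions satisfying \eqref{valid} for it.

Fix a label $(\Delta,\Delta_1,\Delta_2,\Delta_3,u_1,u_2,u_3)$ and points $o_v\in\Delta_v$. For a point $p$ with this label, let $I_v$ be the arc of directions from $\Delta_v$ to $p$. The six arcs $I_v$, $I_v+\pi$ are disjoint, so $p$ also lies inside the counterclockwise triangle $o_1o_2o_3$. On the interior of this triangle, choose the direction $\theta_v(x)$ from $o_v$ to $x$ continuously, with $\theta_1<\theta_2<\theta_3<\theta_4=\theta_1+2\pi$. Lift $I_v$ so that it contains $\theta_v(p)$, and call
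$$(\max I_v,\max I_{v+1}]\subset(\theta_v(p),\theta_v(p)+\pi)$$
the $v$th \emph{phase} of $p$. The three phases make up a full turn.

Modulo $2\pi$, the $v$th phase consists of the directed lines through $p$ that have $\Delta_v$, but not $\Delta_{v+1}$, strictly on their left. Suppose $p\to_\theta p'$ have the same label and $\theta$ is in the $v$th phase of $p$. Then $\theta$ is in the $v$th phase of $p'$ modulo $2\pi$. Since $|\theta_v(p)-\theta_v(p')|<\pi$, it is in that phase itself.

By Lemma \ref{poly}, $0\le g_{pq_v}\le u_v+382r$ on the $v$th phase. On this phase, put
$$h_p=g_{pq_v}+\sum_{i<v}(u_i+382r+1).$$
All these values are less than $T'=n+1200r$, so $h_p(\theta+2\pi)=h_p(\theta)+T'$ extends $h_p$ to a nondecreasing function. By \eqref{gvalid} and the previous paragraph, the functions $h_p$ satisfy \eqref{valid}. By Lemmas \ref{poly} and \ref{few}, each phase splits into $O(r/\eta)$ intervals on which $h_p-f_p$ varies by at most $4\eta$. Lemma \ref{track} now ranks a $1/\Lambda$ fraction of the chosen points with period $T'$ and radius $\rho-24\eta\ge\kappa^3r$.
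\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $n$ is large. Suppose that $r$ satisfies \eqref{range} and that
\begin{equation}\label{inv}
X\text{ has a $(\kappa^3r,\Lambda^{2C_0})$-local ranking of period }n+2400r.
\end{equation}
Apply Theorem \ref{refine} $2390$ times, to reach the period $n+10r$. The radius stays at least $\kappa^{4783}r$, and the bound on the labels stays at most $\Lambda^{C_1}$ for an absolute constant $C_1$. Fix $\eps\le1/(2C_1)$, small enough for Theorem \ref{merge}. Then all these rankings are admissible.

Theorem \ref{merge} now gives a $(\kappa^3r,\Lambda^{C_0})$-local ranking of period $n+1200r$. Halving $r$ replaces $\Lambda$ by $\sqrt\Lambda$. So, after the deletion of at most $2400\cdot2^n$ points, \eqref{inv} holds with $r/2$ in place of $r$.

By Corollary \ref{start}, \eqref{inv} holds for $X=P$ and the least power of two with $2400r\ge n$. After at most $\log n$ halvings, it holds for some $r<10\eps^{-1}\log n\log\log n$. Lemma \ref{count} then yields
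$$|P|\le2400\cdot2^n\log n+2^{2C_0\eps r}\,2^{n+2400r}=2^{n+O(\log n\log\log n)}.$$
A rotation makes the $x$-coordinates of any finite set distinct, so this bounds $ES(n)-1$.
\end{proof}

\begin{corollary}
Every set of $N$ points in general position in the plane contains
$$\log N-O(\log\log N\cdot\log\log\log N)$$
points in convex position.
\end{corollary}
\begin{proof}
For large $N$, take $n=\lfloor\log N-C\log\log N\cdot\log\log\log N\rfloor$. Then $ES(n)\le N$ by Theorem \ref{main}.
\end{proof}

\end{document}
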